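\documentclass[12pt,oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\sync}{\operatorname{sync}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Expansive automorphisms and desynchronization]{Expansive automorphisms and desynchronization of sofic subshifts and finitely presented systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The paper shows that an expansive homeomorphism which commutes with a non-wandering finitely presented system is again finitely presented, and that the two homeomorphisms have the same desynchronization. In particular, an expansive automorphism of an irreducible sofic subshift is sofic, and an expansive automorphism of a non-wandering Smale space of any dimension is a Smale space. The proof produces a canonical cover which is a Smale space for all the expansive automorphisms at once. For an irreducible sofic subshift it is the Fischer cover.
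\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to show that the hyperbolic structure of a sofic subshift, and of its relatives of positive dimension, is inherited by every expansive homeomorphism commuting with it. The natural setting is Fried's class of finitely presented systems, \cite{Fr}. These are the expansive factors of subshifts of finite type or, equivalently, the expansive homeomorphisms with Markov partitions. The zero-dimensional ones are the sofic subshifts, and the class also contains the pseudo-Anosov maps and all Smale spaces. A finitely presented system differs from a Smale space by the closed set of points near which the local product structure breaks down. For a sofic subshift this set is the desynchronization introduced by Thomsen in \cite{Th2}, and we keep that name in general. Our main result, Theorem \ref{main}, says that \emph{if $(Y,S)$ is finitely presented with dense periodic points and $T$ is an expansive homeomorphism commuting with $S$, then $(Y,T)$ is finitely presented and has the same desynchronization as $(Y,S)$.}

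The problem goes back to Nasu, who asked in \cite[Question 2.a]{N1} whether an expansive automorphism of a subshift of finite type is of finite type. A reducible counterexample by D. Fiebig, presented in \cite{B1}, shows that some recurrence must be assumed, and the irreducible case is the subject of Section 12 in Boyle's list \cite{B2}. Positive answers were obtained for positively expansive endomorphisms, \cite{N1}, \cite{Ku}, \cite{BFF}, and for one-sided resolving automorphisms, \cite{N2}; see also \cite{JK}. Boyle showed in \cite{B1} that an expansive automorphism of a non-wandering subshift of finite type cannot be a strictly sofic almost Markov shift. For $\Z^d$-actions on arbitrary compact metric spaces, Boyle and Lind proved in \cite{BL} that local product structure is shared by the elements of an expansive component, but their argument does not connect different components.

Our theorem contains the irreducible case of Nasu's question. That case, however, has neither of the two difficulties which occupy this paper. The first is that in positive dimension the space-time diagrams of $S$ and $T$ are not governed by an exact local rule. We deal with it in Sections \ref{secsplit} and \ref{secsmale}. We round the diagrams off by a cellular automaton, use entropy to glue them over sets of almost full measure on the exponential scale, and show that a single failure of gluing would make these sets exponentially small. The outcome is that an expansive automorphism of a non-wandering Smale space is a Smale space. The second difficulty is already present for sofic subshifts. Automorphisms lift to the canonical covers, but the lifts need not be expansive; Example \ref{pinch} shows that this goes wrong for Krieger's future cover. In Sections \ref{seccover} and \ref{secmain} we prove that the lifts are expansive on the part of the future cover which is generated by the synchronizing points.

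Several ideas are borrowed. It is familiar that the entropy of a cellular automaton is carried by a strip of bounded width, cf. \cite{M}, and Lemma \ref{glue} exploits the resulting equalities. To derive a product structure of unstable sets from entropy is in the spirit of the work of Einsiedler and Katok on homogeneous actions, \cite{EK}. The cover in Section \ref{seccover} is that of Krieger, \cite{Kr}, in the sofic case. Resolving covers of general finitely presented systems were constructed by Fisher, \cite{Fi}, see also \cite{P}, and we claim no novelty for their existence. A construction is included because we need to recognize the points of the cover from their unstable sets, much as in \cite{Th1}.

\section{Terminology and notation}

A \emph{system} $(Y,S)$ is a compact metric space $(Y,d)$ with a homeomorphism $S$, and an \emph{automorphism} of it is a homeomorphism of $Y$ commuting with $S$. We call the system \emph{non-wandering} when its periodic points are dense. For subshifts and graphs we follow \cite{LM} and \cite{Th2}. In particular, $X_G$ is the edge shift of the graph $G$, and SFT stands for subshift of finite type. Set
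\begin{align*}
W^u_\epsilon(y)&:=\{z\in Y:\ d(S^iy,S^iz)\le\epsilon \text{ for all } i\le 0\},\\
W^s_\epsilon(y)&:=\{z\in Y:\ d(S^iy,S^iz)\le\epsilon \text{ for all } i\ge 0\},\\
\U(y)&:=\{z\in Y:\ d(S^iy,S^iz)\to 0 \text{ as } i\to-\infty\}.
\end{align*}
These symbols always refer to $S$. The system is \emph{expansive}, with constant $c>0$, when $W^u_c(y)\cap W^s_c(y)=\{y\}$ for all $y$. By compactness there is then for every $\eta>0$ an $N$ such that
\begin{equation}\label{unif}
d(S^iy,S^iz)\le c \ \text{ for } |i|\le N \quad\Longrightarrow\quad d(y,z)\le\eta .
\end{equation}
Consequently $S^{-n}W^u_c(y)\subseteq W^u_\eta(S^{-n}y)$ for $n\ge N$, and $W^u_c(y)\subseteq\U(y)$.

The \emph{future set} of a point $y$ in an expansive system is
$$
F(y):=\{z\in Y:\ W^u_{c/2}(y)\cap W^s_{c/2}(z)\ne\emptyset\}.
$$
When $z\in F(y)$ the intersection consists of one point, the \emph{bracket} $\langle y,z\rangle$. The bracket has a closed graph and is therefore continuous. If $z\in W^u_{c/2}(y)$, then $z\in F(y)$ and $\langle y,z\rangle=z$.

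\begin{lemma}\label{small}
For every $\eta>0$ there is a $\delta>0$ such that $\langle y,z\rangle\in W^u_\eta(y)\cap W^s_\eta(z)$ whenever $z\in F(y)$ and $d(y,z)\le\delta$.
\end{lemma}
\begin{proof}
Take $N$ from \eqref{unif}, and take $\delta$ so small that $d(S^iy,S^iz)\le c/2$ for $|i|\le N$. The orbit of $\langle y,z\rangle$ is then within $c$ of that of $y$ on $(-\infty,N]$, and within $c$ of that of $z$ on $[-N,\infty)$. Now apply \eqref{unif}.
\end{proof}

As in \cite{DS}, a point is \emph{synchronizing} when it has a neighborhood $O$ such that $O\subseteq F(y)$ for all $y\in O$. The open set of such points is denoted by $\sync(Y,S)$, and the \emph{desynchronization} is
$$
\eth(Y,S):=Y\setminus\sync(Y,S).
$$
By Lemma \ref{small} these sets do not depend on $d$ or $c$, and they are preserved by conjugacies. A point of a subshift is synchronizing exactly when it contains a synchronizing word, so the definition extends that of \cite{Th2}.

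A \emph{Smale space} is an expansive system with $\eth(Y,S)=\emptyset$. Equivalently, $\langle y,z\rangle$ is defined whenever $d(y,z)$ is sufficiently small. These are the expansive systems with the shadowing property, and up to a change of metric they are the Smale spaces of Ruelle, \cite{O}. A system is \emph{finitely presented} when it is expansive and a factor of an SFT. In dimension zero the expansive systems, the finitely presented systems and the Smale spaces are, up to conjugacy, the subshifts, the sofic subshifts and the SFTs, respectively. We use the following classical result, see \cite{Bo} and \cite[Chapter 7]{R}.

\begin{thm}\label{bowen}
A non-wandering Smale space is the disjoint union of finitely many irreducible Smale spaces. An irreducible Smale space $(X,S)$ has a unique measure $\mu$ of maximal entropy, and there are a strongly connected graph $G$ and a factor map $\theta:X_G\to X$ which takes the Parry measure to $\mu$.
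\end{thm}

When an automorphism $T$ is given and $E\subseteq\Z^2$, we set
$$
d_E(y,z):=\sup_{(i,j)\in E}d(S^iT^jy,S^iT^jz).
$$
Thus $S$ acts along rows and $T$ along columns. For $I\subseteq\Z$ we write $d_I$ for $d_{I\times\{0\}}$. The two left quadrants are
$$
Q^-:=(-\infty,0]\times(-\infty,0],\qquad Q^+:=(-\infty,0]\times[0,\infty).
$$

\section{The splitting of unstable sets}\label{secsplit}

\subsection{The splitting theorem}

We say that an automorphism $T$ of $(X,S)$ is \emph{expansive on unstable sets} when there is a $c>0$ such that $d_{Q^-\cup Q^+}(x,x')\le c$ implies $x=x'$. Every expansive automorphism has this property. The weaker notion is needed in Section \ref{secmain}.

\begin{thm}\label{split}
Let $(X,S)$ be a non-wandering Smale space and $T$ an automorphism which is expansive on unstable sets. For every $\epsilon>0$ there is a $\delta>0$ such that, when $y\in X$ and $z\in W^u_\delta(y)$, there is a $w\in X$ with
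$$
d_{Q^-}(w,y)\le\epsilon\quad\text{and}\quad d_{Q^+}(w,z)\le\epsilon .
$$
\end{thm}

The rest of the section is devoted to the proof. By uniform continuity, neither the hypothesis nor the conclusion changes when $T$ is replaced by a positive power. Since $T$ permutes the irreducible pieces of $X$, we may assume that $X$ is irreducible. The measure $\mu$ of Theorem \ref{bowen} is then invariant under $T$, by its uniqueness.

Let $c$ serve both as an expansivity constant for $S$ and as the constant in the hypothesis on $T$. We may assume that $5\epsilon\le c$. By compactness there is an $r\ge1$ such that, with $B:=[-r,0]\times[-r,r]$,
\begin{equation}\label{rule}
d_B(x,x')\le c\ \Longrightarrow\ d(Sx,Sx')\le\epsilon/4 ,
\end{equation}
and by \eqref{unif} there is an $R$ such that
\begin{equation}\label{row}
d_{[-R,R]}(x,x')\le c\ \Longrightarrow\ d_B(x,x')\le\epsilon .
\end{equation}
For $b\ge0$ let $\J_b$ be the set of pairs $(y,z)$ for which there is a $w\in X$ with
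$$
d_{[-b,0]\times[-b,0]}(w,y)\le\epsilon\quad\text{and}\quad d_{[-b,0]\times[0,b]}(w,z)\le\epsilon .
$$
The sets $\J_b$ are closed and decrease with $b$. By compactness it suffices to find a $\delta$ such that $(y,z)\in\J_b$ for all $b$ when $z\in W^u_\delta(y)$.

\begin{lemma}\label{move}
If $(y,z)\in\J_{b+r}$ and $d_{[-R,R]}(y,z)\le c$, then $(Sy,Sz)\in\J_b$.
\end{lemma}
\begin{proof}
Let $w$ show that $(y,z)\in\J_{b+r}$, and let $-b\le j\le0$. The set $B+(0,j)$ is contained in the union of $[-r,0]\times[-b-r,0]$ and $[-r,0]\times[0,r]$. On the first of these $w$ is within $\epsilon$ of $y$. On the second $w$ is within $\epsilon$ of $z$, and $z$ is within $\epsilon$ of $y$ by \eqref{row}. Hence $d(ST^jw,ST^jy)\le\epsilon$ by \eqref{rule}. In the same way $d(ST^jw,ST^jz)\le\epsilon$ for $0\le j\le b$. So $Sw$ shows that $(Sy,Sz)\in\J_b$.
\end{proof}

\subsection{Rounding off by a cellular automaton}

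Let $A\subseteq X$ be a finite $\epsilon/4$-dense set. A pattern $\omega\in A^E$, where $E\subseteq\Z^2$, \emph{traces} $x\in X$ when $d(\omega_{(i,j)},S^iT^jx)\le\epsilon/2$ for all $(i,j)\in E$. Two points traced by the same pattern satisfy $d_E\le\epsilon$.

Define $\Phi:A^B\to A$ as follows. If $\omega\in A^B$ traces at least one point, choose such a point $x_0$ and let $\Phi(\omega)$ be an element of $A$ within $\epsilon/4$ of $Sx_0$. Otherwise let $\Phi(\omega)$ be arbitrary. By \eqref{rule},
\begin{equation}\label{round}
d(\Phi(\omega),Sx)\le\epsilon/2\quad\text{for every $x$ traced by $\omega$.}
\end{equation}
Let $\Omega$ be the set of $\omega\in A^{\Z^2}$ which trace a point of $X$ and satisfy
\begin{equation}\label{ca}
\omega_{(i+1,j)}=\Phi\big((\omega_{(i,j)+e})_{e\in B}\big)
\end{equation}
for all $(i,j)$. This is a $\Z^2$-subshift. The point $p(\omega)$ traced by $\omega\in\Omega$ is unique, and the map $p:\Omega\to X$ is equivariant. It is continuous because its graph is closed.

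\begin{lemma}\label{lift}
There is a $\Z^2$-invariant Borel probability measure $m$ on $\Omega$ which $p$ takes to $\mu$.
\end{lemma}
\begin{proof}
Given $x\in X$ and $n\in\mathbb N$, choose a pattern on $(-\infty,-n]\times\Z$ which traces $x$, and extend it to the right by \eqref{ca}. The extension traces $x$ by \eqref{round}. Letting $n\to\infty$ along a subsequence we get an $\omega\in\Omega$ with $p(\omega)=x$. Thus $p$ is surjective, and the probability measures on $\Omega$ which map to $\mu$ form a non-empty, compact, convex and invariant set. It has a fixed point by the Markov--Kakutani theorem.
\end{proof}

From now on $\omega$ is random with distribution $m$, and $H$ denotes Shannon entropy. For a finite interval $I\subseteq\Z$, let $P_I$ and $C_I$ be the restrictions of $\omega$ to $(-\infty,0]\times I$ and $\{1\}\times I$.

\begin{lemma}\label{glue}
Let $b\ge r$ and $N\ge0$. The following holds for almost every value of $P:=P_{[-b,b]}$. Suppose that two patterns on $[1,N]\times[-b,b]$ have positive conditional probability given $P$ and agree on the rows in $[-r,r]$. Then the pattern which agrees with the first on the rows in $[-b,r]$, and with the second on the rows in $[-r,b]$, also has positive conditional probability.
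\end{lemma}
\begin{proof}
Let $I=[s,t]$ have $n\ge2r$ elements. The number $h(n):=H(C_I\mid P_I)$ is the entropy of the horizontal shift on the strip $\Z\times I$, and it is therefore non-decreasing in $n$. By \eqref{ca}, $C_{[s+r,t-r]}$ is a function of $P_I$. Hence $h(n)=f(n)+g(n)$, where
$$
f(n):=H\big(C_{(t-r,t]}\mid P_I\big),\qquad g(n):=H\big(C_{[s,s+r)}\mid P_I,\,C_{[s+r,t]}\big).
$$
These numbers depend only on $n$ since $m$ is invariant under the vertical shift. Keeping $t$ fixed we see that $f$ is non-increasing, and keeping $s$ fixed we see that $g$ is non-increasing. As their sum is non-decreasing, both are constant.

Two conditional entropies of a finite random variable, with respect to nested $\sigma$-algebras, agree only when the conditional distributions agree. Comparing $n=2b+1$ with $n=2r$, we conclude that almost surely the conditional probability of a value of $C_{[-b,b]}$, given $P$, is a product of
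\begin{itemize}
\item a factor which depends only on the top $2r$ rows of $(P,C_{[-b,b]})$,
\item a factor which depends only on the bottom $2r$ rows, and
\item for each $j\in[-b+r,b-r]$ the indicator function of the condition \eqref{ca} at $(0,j)$, which involves only the rows in $[j-r,j+r]$.
\end{itemize}
Each factor involves only rows in $[-b,r]$ or only rows in $[-r,b]$. By stationarity and induction on $N$, for almost every $P$ the conditional probability of every pattern on $[1,N]\times[-b,b]$ is the product of the corresponding factors for its $N$ columns. It is thus a function of the rows in $[-b,r]$ times a function of the rows in $[-r,b]$. The lemma follows.
\end{proof}

For a closed set $K\subseteq X$ and $n\ge1$, set
$$
K^{(n)}:=\{x\in X:\ d_{[1,n]}(x,y)\le\epsilon\text{ for some }y\in K\}.
$$

\begin{lemma}\label{large}
There is a sequence $s_n$ with $s_n/n\to0$ and the following property. For all $n\ge1$ and $b\ge r$ there is a closed set $K\subseteq X$ such that
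\begin{itemize}
\item[a)] $(y,z)\in\J_b$ and $z\in W^u_\epsilon(y)$ for all $y,z\in K$, and
\item[b)] $\mu(K^{(n)})\ge e^{-s_n}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Z_i$ and $V_i$ be the restrictions of $\omega$ to $\{i\}\times[-r,r]$ and $\{i\}\times[-b,b]$, and let $h$ be the entropy rate of the process $(Z_i)$. Set
$$
s_n:=H(Z_{[1,n]})-nh+1 .
$$
Then $s_n/n\to0$, and $s_n$ does not depend on $b$. Let $P=V_{(-\infty,0]}$ and write $\mathcal I$ for mutual information. Since $H(V_{[1,t]}\mid P)$ is $t$ times the entropy rate of $(V_i)$,
$$
\mathcal I(Z_{[1,t]};P)\le\mathcal I(V_{[1,t]};P)=o(t).
$$
It follows that $H(Z_{[1,kn]}\mid P)\ge knh-o(k)$ as $k\to\infty$. By the chain rule there is a multiple $N\ge0$ of $n$ with $H(Z_{(N,N+n]}\mid P,Z_{[1,N]})\ge nh-1$. That is,
$$
\mathcal I\big(Z_{(N,N+n]};\,P,Z_{[1,N]}\big)\le s_n .
$$
The left-hand side is the mean relative entropy of the conditional distribution of $Z_{(N,N+n]}$ with respect to the unconditional one. By Jensen's inequality this relative entropy is at least $-\log m(Z_{(N,N+n]}\in\mathcal S)$, where $\mathcal S$ is the support of the conditional distribution. Hence
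\begin{equation}\label{support}
m\big(Z_{(N,N+n]}\in\mathcal S\big)\ge e^{-s_n}
\end{equation}
for a set of values of $(P,Z_{[1,N]})$ of positive measure. Fix such a value, outside the null sets for Lemma \ref{glue} and for the disintegration of $m$.

Let $\Omega_0$ be the closed set of $\omega\in\Omega$ which have the chosen values of $P$ and $Z_{[1,N]}$, and for which $V_{[1,N]}$ has positive conditional probability given $P$. Set $K:=S^Np(\Omega_0)$. Let $\omega,\omega'\in\Omega_0$. They agree on $(-\infty,N]\times\{0\}$. By Lemma \ref{glue} there is an $\omega''\in\Omega$ which agrees with $\omega$ on $(-\infty,N]\times[-b,0]$ and with $\omega'$ on $(-\infty,N]\times[0,b]$. This gives a), with $w=S^Np(\omega'')$.

The conditional measure is carried by $\Omega_0$, so every element of $\mathcal S$ is the value of $Z_{(N,N+n]}$ at a point of $\Omega_0$. Therefore $S^Np(\omega)\in K^{(n)}$ for every $\omega\in\Omega$ with $Z_{(N,N+n]}\in\mathcal S$, and b) follows from \eqref{support}.
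\end{proof}

\subsection{Completing the proof of Theorem \ref{split}}

By Lemma \ref{small} there is a $\delta\le c/2$ such that $\langle y,z\rangle$ is defined, and $d_{(-\infty,R]}(\langle y,z\rangle,y)\le\epsilon$, whenever $d(y,z)\le2\delta$. Assume for a contradiction that $z\in W^u_\delta(y)$ and $(y,z)\notin\J_b$ for some $b$. The bracket is continuous, $\langle y,z\rangle=z$, and $\J_b$ is closed. We can therefore replace $(y,z)$ by $(y',\langle y',z\rangle)$ for any $y'$ close to $y$. In this way we arrange that
$$
(y,z)\notin\J_b,\qquad d_{(-\infty,R]}(y,z)\le\epsilon,
$$
and that the backward orbit of $y$ visits every non-empty open set infinitely often.

Let $\theta:X_G\to X$ be as in Theorem \ref{bowen}, and let $\nu$ be the Parry measure. After passing to a higher block graph we may assume that $d(\theta(x),\theta(x'))\le\epsilon$ when $x_0=x'_0$. The closed sets $\theta\{x:\ x_0\text{ starts at }v\}$, $v\in V_G$, cover $X$. Fix a vertex $v$ for which this set has a non-empty interior $O$. Since $z\in\U(y)$, there are arbitrarily large $a\ge R$ such that $S^{-a}y$ and $S^{-a}z$ both lie in $O$. By \eqref{unif} we can take such an $a$ so large that
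\begin{equation}\label{bad}
d_{[-a,a]}(y_1,y)\le c\ \text{ and }\ d_{[-a,a]}(z_1,z)\le c\quad\Longrightarrow\quad(y_1,z_1)\notin\J_b .
\end{equation}
Choose preimages of $y$ and $z$ under $\theta$ whose edges with index $-a$ start at $v$, and let $\lambda_y$ and $\lambda_z$ be their restrictions to $[-a,a]$. For each vertex $u$ choose a path $\gamma_u$ from $u$ to $v$ of length at most $\#V_G$. Set $\ell:=2a+1+\#V_G$.

Let $n\ge1$, and let $K$ be the set which Lemma \ref{large} provides for $n$ and $b+nr$. Consider a path $\xi\in X_G[1,t]$ ending at $u$, where $t\ge1$ and $t+\ell\le n$. We claim that the cylinder sets of $\xi\gamma_u\lambda_y$ and $\xi\gamma_u\lambda_z$, both starting at index $1$, cannot both meet $\theta^{-1}(K^{(n)})$. Suppose that they do. Then there are $y_1,z_1\in K$ which on $[1,n]$ are within $\epsilon$ of the images of points from the two cylinders. With $k:=t+|\gamma_u|+a+1$ we have
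$$
d_{[-a,a]}(S^ky_1,y)\le2\epsilon,\qquad d_{[-a,a]}(S^kz_1,z)\le2\epsilon ,
$$
so $(S^ky_1,S^kz_1)\notin\J_b$ by \eqref{bad}. On the other hand, the orbits of $y_1$ and $z_1$ are within $\epsilon$ of each other on $(-\infty,0]$, within $3\epsilon$ on $[1,k-a)$, and within $5\epsilon\le c$ on $[k-a,k+R]$. Since $(y_1,z_1)\in\J_{b+kr}$, we get from $k$ applications of Lemma \ref{move} that $(S^ky_1,S^kz_1)\in\J_b$. This contradiction proves the claim.

Let $\kappa>0$ be the $\ell$'th power of the least transition probability of the Markov measure $\nu$ along an edge of $G$. Let $A_t$ be the union of the cylinder sets over $[1,t]$ which meet $\theta^{-1}(K^{(n)})$. The claim shows that $\nu(A_{t+\ell})\le(1-\kappa)\nu(A_t)$ when $t\ge1$ and $t+\ell\le n$. Hence
$$
e^{-s_n}\le\mu(K^{(n)})\le(1-\kappa)^{\lfloor(n-1)/\ell\rfloor}.
$$
This is impossible for large $n$, because $\kappa$ and $\ell$ do not depend on $n$ and $s_n/n\to0$. \qed

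\section{Expansive automorphisms of Smale spaces}\label{secsmale}

\begin{thm}\label{smale}
Let $(X,S)$ be a non-wandering Smale space and $T$ an expansive automorphism of it. Then $(X,T)$ is a non-wandering Smale space.
\end{thm}

In this section $c$ is an expansivity constant for both $S$ and $T$, and $D:=\{0\}\times(-\infty,0]$. Thus $d_D(y,z)\le\epsilon$ means that $z$ is in the local unstable set of $y$ for $T$. We first show that these sets vary continuously.

\begin{lemma}\label{cont}
For every $\epsilon>0$ there is a $\delta>0$ with the following property. If $d_D(y,z)\le\delta$ and $y_k\to y$, there is a sequence $z_k\to z$ such that $d_D(y_k,z_k)\le\epsilon$ for all large $k$.
\end{lemma}
\begin{proof}
We begin by proving the statement with $Q^-$ in place of $D$. We may assume that $\epsilon\le c/2$. Let $\delta_1$ correspond to $\epsilon$ in Theorem \ref{split}. Take $\delta\le\epsilon$ such that $\langle y,z\rangle$ is defined and lies in $W^u_{\delta_1}(y)$ when $d(y,z)\le2\delta$. Suppose that $d_{Q^-}(y,z)\le\delta$ and $y_k\to y$. For large $k$ the points $z'_k:=\langle y_k,z\rangle$ lie in $W^u_{\delta_1}(y_k)$, and they converge to $\langle y,z\rangle=z$. Theorem \ref{split} gives points $z_k$ with
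$$
d_{Q^-}(z_k,y_k)\le\epsilon,\qquad d_{Q^+}(z_k,z'_k)\le\epsilon .
$$
A limit point $z^*$ of $(z_k)$ satisfies $d_{Q^-\cup Q^+}(z^*,z)\le\epsilon+\delta\le c$. Hence $z_k\to z$.

Replacing $S$ by $S^{-1}$ we get the same statement for $Q':=[0,\infty)\times(-\infty,0]$.

Let $\epsilon'\le c/2$ be small enough to serve as $\delta$ in these two statements, applied with $\epsilon/2$, and so small that $T^{-1}$ takes $\epsilon'$-close points to $c/2$-close points. Choose $\delta$ such that $\langle y,z\rangle\in W^u_{\epsilon'}(y)\cap W^s_{\epsilon'}(z)$ when $d(y,z)\le\delta$. If $d_D(y,z)\le\delta$, the brackets $\langle T^{-j}y,T^{-j}z\rangle$ are defined for all $j\ge0$, and by uniqueness $T^{-1}$ takes each of them to the next. So $w:=\langle y,z\rangle$ satisfies $d_{Q^-}(y,w)\le\epsilon'$ and $d_{Q'}(w,z)\le\epsilon'$. When $y_k\to y$ we obtain first $w_k\to w$ with $d_{Q^-}(y_k,w_k)\le\epsilon/2$, and then $z_k\to z$ with $d_{Q'}(w_k,z_k)\le\epsilon/2$. This suffices because $D=Q^-\cap Q'$.
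\end{proof}

\emph{Proof of Theorem \ref{smale}:} Let $\epsilon:=c/4$ and take $\delta\le\epsilon$ from Lemma \ref{cont}. Let $N$ correspond to $\delta$ in \eqref{unif}, applied to $T$. Choose $\eta>0$ such that $d(x,x')\le\eta$ implies $d(T^jx,T^jx')\le\delta$ for $0\le j\le N+1$. There is an $M\ge N$ with the following property:
\begin{itemize}
\item[($*$)] If $d(T^{-j}x,T^{-j}x')\le\delta$ for $0\le j\le M$, there is an $x''$ with $d_D(x,x'')\le\epsilon$ and $d(x'',x')\le\eta$.
\end{itemize}
Indeed, counterexamples $(x_k,x'_k)$ for $M=k$ would converge along a subsequence to a pair $(x,x')$ with $d_D(x,x')\le\delta$, and Lemma \ref{cont} would give a contradiction.

Let $y$ and $z$ be so close that $d(T^jy,T^jz)\le\delta$ for $|j|\le M$. Set $o_j:=T^jy$ for $j<0$ and $o_j:=T^jz$ for $j\ge0$. We construct points $w_n$, $n\ge M$, such that
\begin{equation}\label{trace}
d(T^jw_n,o_j)\le\delta\quad\text{for all } j\le n .
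\end{equation}
Take $w_M:=y$. Given $w_n$, apply ($*$) to $x=T^nw_n$ and $x'=T^nz$, and set $w_{n+1}:=T^{-n}x''$. Then $d(T^lw_{n+1},o_l)\le\epsilon+\delta$ for all $l\le n+N+1$. Let $j\le n+1$. On $[j-N,j+N]$ the sequence $(o_l)$ is within $\delta$ of the $T$-orbit of $y$ if $j<0$, and of $z$ if $j\ge0$. On this interval the orbit of $w_{n+1}$ is therefore within $\epsilon+2\delta\le c$ of the same orbit. By the choice of $N$ we get $d(T^jw_{n+1},o_j)\le\delta$, which is \eqref{trace} for $n+1$.

A limit point $w$ of $(w_n)$ satisfies $d(T^jw,T^jy)\le c/2$ for $j\le0$ and $d(T^jw,T^jz)\le c/2$ for $j\ge0$. So $(X,T)$ is a Smale space. Finally, the set of fixed points of $S^n$ is finite and $T$-invariant. Hence every $S$-periodic point is $T$-periodic, and $(X,T)$ is non-wandering. \qed

\section{The future cover of a finitely presented system}\label{seccover}

Throughout this section $(Y,S)$ is non-wandering and finitely presented, with expansivity constant $c$.

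\subsection{The construction}

\begin{lemma}\label{types}
The set $\sync(Y,S)$ is dense in $Y$, and there is a map $\tau$ from $Y$ to a finite set such that $W^u_{c/8}(y)\subseteq F(y')$ whenever $\tau(y)=\tau(y')$.
\end{lemma}
\begin{proof}
Let $\theta:X_G\to Y$ be a factor map, recoded so that the closed sets $R_e:=\theta\{x:\ x_0=e\}$, $e\in E_G$, have diameter at most $c/8$. By splicing rays we see that $W^u_{c/8}(z')\cap W^s_{c/8}(z)\ne\emptyset$ for all $z,z'\in R_e$. The interior points of the sets $R_e$ are therefore synchronizing, and they are dense. Set
$$
\tau(y):=\{e\in E_G:\ R_e\cap W^u_{c/8}(y)\ne\emptyset\}.
$$
Suppose that $\tau(y)=\tau(y')$ and $z\in W^u_{c/8}(y)$. Choose $e$ with $z\in R_e$, and then $z'\in R_e\cap W^u_{c/8}(y')$. A point of $W^u_{c/8}(z')\cap W^s_{c/8}(z)$ shows that $z\in F(y')$.
\end{proof}

By Lemma \ref{small} we can fix $\delta_0\le c/8$ such that $\langle y,z\rangle\in W^u_{c/8}(y)\cap W^s_{c/8}(z)$ when $z\in F(y)$ and $d(y,z)\le2\delta_0$. We write $y\asymp y'$ when
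$$
d(y,y')\le\delta_0,\qquad W^u_{\delta_0}(y)\subseteq F(y')\qquad\text{and}\qquad W^u_{\delta_0}(y')\subseteq F(y).
$$
Note that $y\asymp y'$ when $y'\in W^u_{\delta_0}(y)$.

\begin{lemma}\label{prop}
For every $\eta\in(0,\delta_0]$ there is an $N(\eta)$ with the following property. Suppose that $n\ge N(\eta)$, that $d(S^iy,S^iy')\le\delta_0$ for $0\le i\le n$, and that $W^u_\eta(y)\subseteq F(y')$ and $W^u_\eta(y')\subseteq F(y)$. Then $S^ny\asymp S^ny'$.
\end{lemma}
\begin{proof}
Take $N(\eta)$ from \eqref{unif}, and let $S^nz\in W^u_{\delta_0}(S^ny)$. Then $z\in W^u_\eta(y)\subseteq F(y')$ and $d(z,y')\le2\delta_0$. The orbit of $w:=\langle y',z\rangle$ is within $c/8$ of that of $y'$ on $(-\infty,0]$, and within $c/8$ of that of $z$ on $[0,\infty)$. On $[0,n]$ it is within $c/8+2\delta_0\le c/2$ of the orbit of $y'$. So $S^nw$ shows that $S^nz\in F(S^ny')$. The other inclusion follows by symmetry.
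\end{proof}

Set
$$
\mathcal V_N:=\{(y,y'):\ S^iy\asymp S^iy'\text{ for }|i|\le N\}.
$$
Two sequences $(y_k)$ and $(y'_k)$ in $Y$ are \emph{parallel} when, for every $N$, we have $(y_k,y'_k)\in\mathcal V_N$ for all large $k$.

\begin{lemma}\label{crit}
The sequences $(y_k)$ and $(y'_k)$ are parallel if and only if $d(y_k,y'_k)\to0$ and there is an $\eta>0$ such that, for arbitrarily large negative $i$,
$$
W^u_\eta(S^iy_k)\subseteq F(S^iy'_k)\quad\text{and}\quad W^u_\eta(S^iy'_k)\subseteq F(S^iy_k)\quad\text{for all large }k .
$$
Parallelism is an equivalence relation. It does not depend on $d$, $c$ or $\delta_0$, and it is preserved by conjugacies.
\end{lemma}
\begin{proof}
The condition is necessary by \eqref{unif} and sufficient by Lemma \ref{prop}.

Suppose that $(y_k)$ is parallel to $(y'_k)$, and $(y'_k)$ to $(y''_k)$. Let $2\eta\le\delta_0$ correspond to $\delta_0$ in Lemma \ref{small}. Fix $i$, let $k$ be large, and let $z\in W^u_\eta(S^iy_k)$. Then $z':=\langle S^iy'_k,z\rangle$ lies in $W^u_{\delta_0}(S^iy'_k)\cap W^s_{\delta_0}(z)$, and $\langle S^iy''_k,z'\rangle$ lies in $W^u_{c/8}(S^iy''_k)\cap W^s_{c/8}(z')$. Hence $z\in F(S^iy''_k)$. By symmetry and the first part, $(y_k)$ is parallel to $(y''_k)$.

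Let $\psi$ be a conjugacy onto $(Y',S)$; it may be the identity map, with other choices of metric and constants on $Y'$. Given $\epsilon>0$, uniform continuity of $\psi^{-1}$ and Lemma \ref{small} provide an $\eta>0$ such that, for every $i$, all large $k$ and all $z\in W^u_\eta(S^i\psi(y_k))$, the intersection $W^u_\epsilon(S^iy'_k)\cap W^s_\epsilon(\psi^{-1}(z))$ is non-empty. If $\epsilon$ is small we can apply $\psi$ and get $z\in F(S^i\psi(y'_k))$. By symmetry and the first part, $(\psi(y_k))$ and $(\psi(y'_k))$ are parallel.
\end{proof}

By the transitivity just proved there is for each $N$ an $M$ with $\mathcal V_M\circ\mathcal V_M\subseteq\mathcal V_N$. Since $\bigcap_N\mathcal V_N$ is the diagonal, the sets $\mathcal V_N$ are a base for a metrizable uniform structure on $Y$. Let $(\widehat Y,\rho)$ be the completion and $\alpha:Y\to\widehat Y$ the inclusion. Thus $(y_k)$ and $(y'_k)$ are parallel if and only if $\rho(\alpha(y_k),\alpha(y'_k))\to0$. Every sequence $(y_k)$ has a subsequence which converges in $(Y,d)$ and along which $\tau(S^iy_k)$ is eventually constant for each $i$. Such a subsequence is Cauchy by Lemma \ref{types}, so $\widehat Y$ is compact.

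By Lemma \ref{crit} every automorphism of $(Y,S)$, including $S$, extends to a homeomorphism of $\widehat Y$, which we denote by the same letter. The identity map of $Y$ extends to a continuous map $\pi:\widehat Y\to Y$ which commutes with all of them. We call $\widehat Y$ the \emph{future cover} of $(Y,S)$. Since $y\asymp y'$ when $y'\in W^u_{\delta_0}(y)$, there is for every $\epsilon>0$ an $\eta>0$ such that
\begin{equation}\label{alpha}
\alpha(W^u_\eta(y))\subseteq W^u_\epsilon(\alpha(y))\quad\text{for all }y\in Y .
\end{equation}

\subsection{The Fischer cover}

Let $Y_0$ be the set of $y\in Y$ for which the sequence $(S^{-n}y)_{n\ge0}$ has a synchronizing limit point. This set is invariant under all automorphisms, and $\U(y)\subseteq Y_0$ when $y\in Y_0$. It contains the synchronizing periodic points, and these are dense in $Y$ by Lemma \ref{types}. Set
$$
X:=\overline{\alpha(Y_0)}\subseteq\widehat Y .
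$$
Then $\pi(X)=Y$, and every automorphism of $(Y,S)$ lifts to an automorphism of $(X,S)$. We call $\pi:X\to Y$ the \emph{Fischer cover} of $(Y,S)$.

\begin{rem}\label{sofic}
When $Y$ is a sofic subshift, two sequences are parallel if and only if their images under Krieger's map $\alpha_Y:Y\to X_{\mathbb K(Y)}$, see \cite{Kr} or \cite{Th2}, agree on longer and longer central intervals. Since $\alpha_Y$ has dense range, $\widehat Y$ is the edge shift of the future cover $\mathbb K(Y)$. When $Y$ is also irreducible, $X$ is the edge shift of the subgraph whose vertices are the future sets of pasts containing a synchronizing word. This is the minimal right-resolving presentation, so both names have their usual meaning.
\end{rem}

\begin{prop}\label{cover}
$(X,S)$ is a non-wandering Smale space.
\end{prop}
\begin{proof}
Choose $c'>0$ such that $\rho(\alpha(y),\alpha(y'))\le2c'$ implies $y\asymp y'$. Suppose that $\rho(S^ix,S^ix')\le c'$ for all $i$. If $\alpha(y_k)\to x$ and $\alpha(y'_k)\to x'$, then $(y_k)$ and $(y'_k)$ are parallel, and hence $x=x'$. So $S$ is expansive on $X$.

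Let $(y_k)$ and $(y'_k)$ be parallel sequences in $Y_0$. For large $k$ the bracket $w_k:=\langle y_k,y'_k\rangle$ is defined. It belongs to $Y_0$, and by Lemma \ref{small} to $W^u_{\eta_k}(y_k)\cap W^s_{\eta_k}(y'_k)$, where $\eta_k\to0$. Let $\epsilon>0$. By \eqref{alpha}, $\alpha(w_k)\in W^u_\epsilon(\alpha(y_k))$ for large $k$, and $(w_k)$ is parallel to $(y_k)$ and hence to $(y'_k)$. Given $N$, set $i_0:=-N-N(\delta_0)$. For large $k$ we have $S^{i_0}w_k\asymp S^{i_0}y'_k$, and the two orbits are within $\delta_0$ of each other on $[i_0,\infty)$. By Lemma \ref{prop}, $S^iw_k\asymp S^iy'_k$ for all $i\ge-N$. Hence $\alpha(w_k)\in W^s_\epsilon(\alpha(y'_k))$ for large $k$. This shows that $W^u_\epsilon(x)\cap W^s_\epsilon(x')$ meets $X$ whenever $x,x'\in\alpha(Y_0)$ are sufficiently close. By compactness the same holds for $x,x'\in X$, so $(X,S)$ is a Smale space.

Let $y\in Y_0$ and $y_k\to y$. Let $s$ be a synchronizing limit point of $(S^{-n}y)$, and take $\eta>0$ such that any two points within $3\eta$ of $s$ lie in each other's future sets. For arbitrarily large negative $i$ we have $d(S^iy,s)<\eta$, so by Lemma \ref{crit} the sequence $(y_k)$ is parallel to the constant sequence $(y)$. That is, $\alpha(y_k)\to\alpha(y)$. Taking the $y_k$ synchronizing and periodic, we see that the periodic points are dense in $X$.
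\end{proof}

In particular, for every $\epsilon>0$ there is a $\delta(\epsilon)>0$ such that for $x,x'\in X$,
\begin{equation}\label{down}
\rho(x,x')\le2\delta(\epsilon)\quad\Longrightarrow\quad\pi\langle x,x'\rangle\in W^u_\epsilon(\pi(x))\cap W^s_\epsilon(\pi(x')).
\end{equation}

\subsection{The unstable sets}

From now on, unstable sets of points of $X$ are taken in $X$. For $x\in X$, set
$$
\W(x):=\pi(\U(x))\subseteq\U(\pi(x)).
$$
Then $\W(Tx)=T\W(x)$ for every automorphism $T$ of $(Y,S)$. The next two lemmas are the counterparts of the facts that the Fischer cover of a sofic subshift is right-resolving and follower-separated.

\begin{lemma}\label{resolving}
For every $\delta>0$ there is an $\eta>0$ such that $x'\in W^u_\delta(x)$ whenever $x'\in\U(x)$ and $\pi(x')\in W^u_\eta(\pi(x))$. In particular, $\pi$ is injective on $\U(x)$.
\end{lemma}
\begin{proof}
Choose $N$ such that $(y,y')\in\mathcal V_N$ implies $\rho(\alpha(y),\alpha(y'))\le\delta$. Choose $\eta$ such that $y'\in W^u_\eta(y)$ implies $d(S^iy,S^iy')\le\delta_0/2$ for $i\le N$. Let $x,x'$ be as stated, and let $\alpha(y_k)\to x$ and $\alpha(y'_k)\to x'$. Since $x'\in\U(x)$, every sufficiently negative $i_0$ has the property that $S^{i_0}y_k\asymp S^{i_0}y'_k$ for large $k$. By Lemma \ref{prop} it follows, for each $i\le N$, that $S^iy_k\asymp S^iy'_k$ for large $k$. Hence $\rho(S^ix,S^ix')\le\delta$ for $i\le0$.
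\end{proof}

\begin{lemma}\label{separated}
If $x,x'\in X$ satisfy $\pi(x)=\pi(x')$ and $\W(x)=\W(x')$, then $x=x'$.
\end{lemma}
\begin{proof}
Set $\delta_1:=\delta(c/4)$, let $\eta_1\le c/4$ correspond to $\delta_1$ in Lemma \ref{resolving}, and set $\delta_2:=\delta(\eta_1)$. Let $\eta\le c$ correspond to $\delta_2$ in \eqref{alpha}. Choose $y_k,y'_k\in Y_0$ with $\alpha(y_k)\to x$ and $\alpha(y'_k)\to x'$.

Let $k$ be so large that $\rho(\alpha(y_k),x)\le\delta_2$ and $\rho(\alpha(y'_k),x')\le\delta_1$, and let $z\in W^u_\eta(y_k)$. Then $v:=\langle x,\alpha(z)\rangle$ lies in $\U(x)$, and $\pi(v)\in W^u_{\eta_1}(\pi(x))\cap W^s_{\eta_1}(z)$ by \eqref{down}. By assumption $\pi(v)=\pi(v')$ for some $v'\in\U(x')$, and $\rho(v',x')\le\delta_1$ by Lemma \ref{resolving}. Using \eqref{down} again,
$$
\pi\langle\alpha(y'_k),v'\rangle\in W^u_{c/4}(y'_k)\cap W^s_{c/4}(\pi(v))\subseteq W^u_{c/2}(y'_k)\cap W^s_{c/2}(z).
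$$
So $W^u_\eta(y_k)\subseteq F(y'_k)$ for large $k$. The hypothesis is symmetric and invariant under $S$, and $\eta$ does not depend on $x$ or $x'$. Since also $d(y_k,y'_k)\to0$, Lemma \ref{crit} shows that the two sequences are parallel. Hence $x=x'$.
\end{proof}

\section{Expansive automorphisms of finitely presented systems}\label{secmain}

\subsection{The main result}

\begin{thm}\label{main}
Let $(Y,S)$ be a non-wandering finitely presented system with Fischer cover $\pi:X\to Y$, and let $T$ be an expansive homeomorphism of $Y$ commuting with $S$. Then
\begin{itemize}
\item[(1)] the lift of $T$ to $X$ is expansive, and $(X,T)$ is a non-wandering Smale space,
\item[(2)] $(Y,T)$ is non-wandering and finitely presented, and
\item[(3)] $\eth(Y,T)=\eth(Y,S)$.
\end{itemize}
\end{thm}

Note that the cover is built from $S$ alone, and works for all $T$ simultaneously. For the proof we take $c$ to be an expansivity constant for both $S$ and $T$ on $Y$, which is harmless by Lemma \ref{crit}.

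\begin{lemma}\label{join}
For every $\epsilon>0$ there is an $\eta>0$ with the following property. If $x\in X$, $y,z\in\W(x)$ and $z\in W^u_\eta(y)$, there is a $w\in\W(x)$ with $d_{Q^-}(w,y)\le\epsilon$ and $d_{Q^+}(w,z)\le\epsilon$.
\end{lemma}
\begin{proof}
Suppose that $x,x'\in X$ and that $\rho_{Q^-\cup Q^+}(x,x')$ is sufficiently small. Then $x'\in\U(x)$, and $\pi(x)=\pi(x')$ because $T$ is expansive on $Y$. So $x=x'$ by Lemma \ref{resolving}. Thus the lift of $T$ is expansive on unstable sets, and Theorem \ref{split} applies to $(X,S)$ by Proposition \ref{cover}. When $\eta$ is small, the preimages of $y$ and $z$ in $\U(x)$ satisfy the condition of that theorem by Lemma \ref{resolving}. The point it provides lies in $\U(x)$, and we let $w$ be its image under $\pi$.
\end{proof}

\begin{lemma}\label{near}
There are $\delta,\eta>0$ such that
$$
\W(x)\cap W^u_\eta(\pi(x))\subseteq\W(x')
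$$
whenever $x,x'\in X$, $\rho(x,x')\le\delta$ and $\pi(x)=\pi(x')$.
\end{lemma}
\begin{proof}
Set $\delta:=\delta(c/2)$, and let $\eta\le c/2$ correspond to $\delta$ in Lemma \ref{resolving}. If $v\in\U(x)$ and $\pi(v)\in W^u_\eta(\pi(x))$, then $\rho(x',v)\le2\delta$. By \eqref{down}, $\pi\langle x',v\rangle$ lies in $W^u_{c/2}(\pi(x))\cap W^s_{c/2}(\pi(v))=\{\pi(v)\}$. Since $\langle x',v\rangle\in\U(x')$, we get $\pi(v)\in\W(x')$.
\end{proof}

\begin{prop}\label{expansive}
The lift of $T$ to $X$ is expansive.
\end{prop}
\begin{proof}
Take $\delta$ and $\eta$ from Lemma \ref{near}, and decrease $\delta$ so that $\pi$ takes $\delta$-close points to $c$-close points. Suppose that $\rho(T^jx,T^jx')\le\delta$ for all $j\in\Z$. Then $\pi(x)=\pi(x')=:y$. By Lemma \ref{separated} and symmetry it suffices to show that $\W(x)\subseteq\W(x')$.

Let $z\in\W(x)$. Let $\eta_1\le c$ correspond to $c/2$ in Lemma \ref{join}, and let $\eta_2$ correspond to $\eta_1/2$. Choose $n\ge0$ such that $S^{-n}z\in W^u_{\eta_2}(S^{-n}y)$, and set $Q_n^\pm:=Q^\pm-(n,0)$. Two applications of Lemma \ref{join} give $z_1,z_2\in\W(x)$ such that
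$$
d_{Q^-_n}(z_1,y),\quad d_{Q^+_n}(z_1,z),\quad d_{Q^-_n}(z_2,z),\quad d_{Q^+_n}(z_2,y)
$$
are all at most $\eta_1/2$.

By \eqref{unif}, applied to $T$ in each column of $Q^-_n$, we have $d_{(-\infty,-n]}(T^{-j}z_1,T^{-j}y)\to0$ as $j\to\infty$. By the continuity of $S,\dots,S^n$ it follows that $T^{-j}z_1\in W^u_\eta(T^{-j}y)$ for large $j$. Lemma \ref{near}, applied to $T^{-j}x$ and $T^{-j}x'$, now shows that $z_1\in\W(x')$. In the same way $T^jz_2\in W^u_\eta(T^jy)$ for large $j$, and hence $z_2\in\W(x')$.

On $Q^-_n\cap Q^+_n$ both $z_1$ and $z_2$ are within $\eta_1/2$ of $y$. We can therefore apply Lemma \ref{join} a third time, now to $S^{-n}x'$, and get a $z'\in\W(x')$ with
$$
d_{Q^-_n}(z',z_2)\le c/2,\qquad d_{Q^+_n}(z',z_1)\le c/2 .
$$
Then $z'$ is within $c$ of $z$ on the whole column $\{-n\}\times\Z$. Since $T$ is expansive on $Y$, it follows that $z=z'\in\W(x')$.
\end{proof}

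\subsection{Completing the proof of Theorem \ref{main}}

Part (1) follows from Proposition \ref{cover}, Proposition \ref{expansive} and Theorem \ref{smale}. By (1) and Theorem \ref{bowen}, $(X,T)$ is a factor of an SFT and has dense periodic points. The same is then true for its factor $(Y,T)$, which proves (2).

By (1) there is an $N$ with the following property: when $y_1,y_2\in Y_0$ and $(y_1,y_2)\in\mathcal V_N$, there is a $w\in Y$ such that
\begin{equation}\label{Tbracket}
d(T^jw,T^jy_1)\le c/2\ \text{ for } j\le0,\qquad d(T^jw,T^jy_2)\le c/2\ \text{ for } j\ge0 .
\end{equation}
Let $y\in\sync(Y,S)$. Choose $\eta\le\delta_0$ such that any two points within $2\eta$ of $y$ lie in each other's future sets, and set $n:=N(\eta)+N$. If $z_1$ and $z_2$ are sufficiently close to $y$, Lemma \ref{prop} gives $S^iz_1\asymp S^iz_2$ for $N(\eta)\le i\le n+N$. So $S^ny$ has an open neighborhood $O$ with $O\times O\subseteq\mathcal V_N$. Thus \eqref{Tbracket} has a solution for all $y_1,y_2\in O\cap Y_0$. By compactness and the density of $Y_0$ it has one for all $y_1,y_2\in O$. This means that $S^ny\in\sync(Y,T)$. Since $S$ is an automorphism of $(Y,T)$, also $y\in\sync(Y,T)$.

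We have shown that $\sync(Y,S)\subseteq\sync(Y,T)$. By (2) the roles of $S$ and $T$ can be interchanged, and (3) follows. \qed

\begin{cor}\label{groups}
Let an abelian group act by homeomorphisms on a compact metric space. If one element defines a non-wandering finitely presented system, then so does every expansive element, and all expansive elements have the same desynchronization. In particular, either all of them or none of them define Smale spaces.
\end{cor}

For $\Z^d$-actions this compares the different expansive components of \cite{BL}. By the results of \cite{Fr} it also follows that every expansive element has Markov partitions and a rational zeta function.

\section{Desynchronization of sofic subshifts}

For subshifts, Theorem \ref{main} and Remark \ref{sofic} give the following.

\begin{cor}\label{corsofic}
Let $Y$ be a non-wandering sofic subshift and $T$ an expansive automorphism of $Y$. Then $(Y,T)$ is conjugate to a sofic subshift, and its desynchronization is $\eth Y$. If $Y$ is irreducible, the lift of $T$ to the minimal right-resolving presentation of $Y$ is conjugate to an SFT.
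\end{cor}

The minimal right-resolving presentation cannot be replaced by the future cover here.

\begin{ex}\label{pinch}
Let $\Sigma$ be the full shift on $\{0,1\}^2$, and write its points as pairs $(u,w)$ of binary sequences. Set $a:=(0,0)$ and $b:=(1,1)$. Let $Y$ be the image of $\Sigma$ under the $2$-block code which sends $aa$ and $bb$ to a new symbol $*$ and keeps all other $2$-blocks. This code identifies $a^\infty$ with $b^\infty$ and is otherwise injective. It is the minimal right-resolving presentation of the mixing sofic subshift $Y$, and $\eth Y=\{*^\infty\}$.

The automorphism $T(u,w):=(\sigma(u),\sigma^{-1}(w))$ descends to $Y$. It is expansive there, because reversing $w$ conjugates it to the shift. The future cover of $Y$ has one additional vertex, the future set of $*^\infty$. A point $y\ne*^\infty$ whose coordinates are $*$ far to the left has two different preimages in the future cover: its preimage in $\Sigma$, and $\alpha_Y(y)$. They agree to the right of the first symbol of $y$ which is not $*$, and the lift of $T$ takes them to the corresponding preimages of $Ty$.

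Let $y$ be the image of $(u,u)$, where $u$ has a single $1$, at the index $-n$. The first symbol of $T^jy$ which is not $*$ has index $-n-|j|-1$. So the two preimages of $T^jy$ agree on $[-n,\infty)$ for every $j\in\Z$. Since $n$ is arbitrary, the lift of $T$ to the future cover is not expansive.
\end{ex}

The derived shift spaces of \cite{Th0} are obtained by iterating the operation $\partial Y=\eth R(Y)$, where $R(Y)$ is the closure of the periodic points, cf. \cite[Section 7]{Th2}. For them no recurrence assumption is needed.

\begin{cor}\label{derived}
Let $Y$ be any sofic subshift and $T$ an expansive automorphism of $Y$. Then $\partial^n(Y,T)=\partial^n(Y,\sigma)$ for all $n$.
\end{cor}
\begin{proof}
Two commuting expansive homeomorphisms have the same periodic points, so $R(Y)$ is the same set for $T$ and $\sigma$. It is a non-wandering sofic subshift, and hence $\partial(Y,T)=\partial(Y,\sigma)$ by Corollary \ref{corsofic}. This subshift is $T$-invariant, and it is sofic by \cite[Section 7]{Th2}. The conclusion follows by induction.
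\end{proof}

\begin{rem}
In Fiebig's example, \cite{B1}, $Y$ is a reducible SFT with an expansive automorphism $T$ which is not of finite type. There $\eth(Y,\sigma)=\emptyset\ne\eth(Y,T)$, so the non-wandering hypothesis cannot be removed from Theorem \ref{main}. Since the desynchronization of an irreducible sofic subshift may have wandering points, the theorem does not decide whether the iterated desynchronizations $\eth^nY$, $n\ge2$, of \cite{Th2} are also the same for $T$ and $\sigma$. We leave that question open.
\end{rem}

\end{document}
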